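\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}

\title{The critical density of sandpiles in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the abelian sandpile on $\ZZ^d$, a site holding at least $2d$ grains topples and gives one grain to each neighbour. When the initial heights are independent Poisson variables, there is a critical mean $\lambda_c(d)$ above which toppling never stops. It is known to lie between $d$ and $2d-1$, and its asymptotic position in this interval has been an open problem.

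We prove that $\lambda_c(d)\le d+10\sqrt{d\log d}$ for large $d$, so that $\lambda_c(d)/d\to1$. This is half of the value suggested by the complete graph. We also prove, in every dimension $d\ge2$, that an i.i.d.\ sandpile explodes as soon as heights at most $d$ are rare enough and unstable sites have positive density, however small.

The proof uses a multiscale minimum principle to extract, from a sandpile that stabilizes, a set with no locally extreme point. We exclude such sets by adapting the convexity and ``polka dot'' method that Esnay, Lutfalla and Theyssier devised for bootstrap percolation on rhombus tilings.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The abelian sandpile was proposed in \cite{BTW87} as a model of self-organized criticality, and its algebraic structure was found in \cite{Dha90}. Each site of $\ZZ^d$ holds some grains of sand, and a site with at least $2d$ grains \emph{topples} by sending one grain to each of its neighbours. Either every site topples finitely often and the configuration \emph{stabilizes}, or every site topples infinitely often and it \emph{explodes}. The standard random initial condition consists of independent Poisson heights of mean $\lambda$. The basic problem is to locate the density $\lambda_c(d)$ that separates the two behaviours.

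The general bounds are $d\le\lambda_c(d)\le 2d-1$ \cite{FR05,FMR09}. In dimension two the upper bound is not attained \cite{HJL19}, and simulations give $\lambda_c(2)\approx2.1253$ \cite{FLW10}. The behaviour for large $d$ is among the open problems discussed in Morris's survey \cite{Mor17}. To our knowledge, no value in $[1,2]$ had been excluded as the limit of $\lambda_c(d)/d$.

There are reasons to expect either end of the interval. On the complete graph the threshold is asymptotic to the degree \cite{FLW10}, which suggests $2d$. Indeed, at density $(2-\varepsilon)d$ the proportion of unstable sites is exponentially small in $d$. Bootstrap percolation suggests $d$ instead. A site with at least $d$ grains topples once $d$ of its neighbours have toppled. If \emph{all} heights are at least $d$, the theorems of \cite{vE87,Sch92} therefore show that rare unstable sites make every site topple, and this forces an explosion. Comparisons of this kind are developed in \cite{FLP10,BR24}.

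The comparison breaks down for Poisson heights, which have arbitrarily large empty regions. If each site is allowed to topple only once, then two adjacent empty sites never topple. Work on bootstrap percolation with obstacles \cite{GM97,GH19} describes only this first round of topplings. The round removes sand from the surroundings of each obstacle, and an explosion requires infinitely many further rounds in the environment thus modified.

In this paper we show that the lower end is the correct one: for large $d$,
\[d\le\lambda_c(d)\le d+10\sqrt{d\log d}.\]
This is Theorem~\ref{thm:poisson}. It follows from an explosion criterion valid in every dimension $d\ge 2$ (Theorem~\ref{thm:criterion}), in which the permitted density of low sites does not depend on the density of unstable ones.

Our method comes from the proof by Esnay, Lutfalla and Theyssier \cite{ELT24} that 2-neighbour bootstrap percolation invades every rhombus tiling. They examine a final configuration and use convexity to leave only polynomially many possible walls of each size. Positive correlation then bounds the probability that a site is enclosed away from $1$. Finally, they test many distant sites with local approximations of this event, which they call the polka dot technique. We apply this scheme to a minimum set of the function that counts topplings. Faces of convex hulls replace walls, and we induct on their dimension, in the spirit of \cite{Sch92}.

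The main new step is to obtain a suitable minimum set. The toppling function dips near low sites, so we discard a neighbourhood of these sites at every scale and prove a minimum principle on what remains. Hierarchies of sparse defects are a classical tool \cite{Gac01}, and multiscale arguments were applied to pinned interfaces in \cite{BT15}. Touching the toppling function by test functions is central to \cite{PS13}.

\paragraph*{Contents of the paper.} Section~\ref{sec:model} defines the model and a class of random configurations to which the Poisson sandpile reduces. Section~\ref{sec:defects} organizes the low sites by scale. Section~\ref{sec:main} proves the main results, with a deterministic part (Subsection~\ref{sec:geometry}) followed by a probabilistic one (Subsection~\ref{sec:proba}). Section~\ref{sec:open} lists some questions.

\section{Sandpile automaton and random configurations}
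\label{sec:model}

Throughout, $d\ge2$ and $\NN=\{0,1,\dots\}$. We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the Euclidean norm. Distances and diameters refer to $|\cdot|$ unless stated otherwise, and $B(x,r)=\{y\in\ZZ^d:|y-x|\le r\}$. Neighbours, paths and components refer to the usual graph of degree $2d$. Its Laplacian is
\[\Delta u(x)=\sum_{y\sim x}\bigl(u(y)-u(x)\bigr).\]

A \emph{configuration} is a map $\eta:\ZZ^d\to\ZZ$. At each step of the sandpile automaton, all sites of height at least $2d$ topple once. If one site topples infinitely often, then so do its neighbours, and hence all sites.

\begin{definition}[Stabilizer]
A \emph{stabilizer} of $\eta$ is a function $u:\ZZ^d\to\NN$ such that $\eta+\Delta u\le2d-1$ everywhere.
\end{definition}

If $\eta$ stabilizes, the number of topplings at each site is a stabilizer. A configuration with no stabilizer therefore explodes.

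Let $\lambda_c(d)$ be the supremum of the $\lambda$ for which i.i.d.\ Poisson heights of mean $\lambda$ stabilize almost surely. We use two published results.
\begin{itemize}
\item An i.i.d.\ configuration with values in $\NN$ and mean less than $d$ stabilizes almost surely \cite{FR05,FMR09}. Thus $\lambda_c(d)\ge d$.
\item Increasing events of a family of independent real random variables are positively correlated (Harris's inequality \cite{Har60}).
\end{itemize}

The following definition collects the properties needed for explosion.

\begin{definition}[Admissible configuration]
A random configuration $\zeta$ is \emph{admissible} if
\begin{enumerate}
\item $\zeta(x)=H\bigl((\omega(x+y))_{y\in B(0,2)}\bigr)$, where $\omega$ is an i.i.d.\ real field on $\ZZ^d$ and $H$ is a measurable non-decreasing function with integer values at least $-2d$;
\item $\PP(\zeta(0)\ge2d)>0$;
\item $\PP(\zeta(0)\le d)\le(100d)^{-10d}$.
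\end{enumerate}
\end{definition}

Poisson heights of mean close to $d$ do not satisfy the last condition, but a local correction remedies this.

\begin{lemma}[Reduction]\label{lem:reduction}
Let $d$ be large enough and $t=\lceil\sqrt{d\log d}\,\rceil$. Let $\eta$ be i.i.d.\ with values in $\NN$, and assume
\[\PP(\eta(0)\ge2d)>0,\qquad \PP(\eta(0)\le d+2t)\le d^{-30}.\]
Then there is an admissible $\zeta$, with $\omega=\eta$, that has a stabilizer whenever $\eta$ has one.
\end{lemma}

\begin{proof}
We may assume $t<d/2$. Call a site \emph{low} if its height is at most $d+2t$, and \emph{crowded} if it has at least $t$ low neighbours. Call it \emph{spoiled} if it has at least $d/2$ low neighbours or at least $t$ crowded neighbours. Let $A$ be the set of sites that are low or crowded, and put
\[\zeta(x)=\begin{cases}
2d&\text{if $\eta(x)\ge2d$ and $x$ has no neighbour in $A$,}\\
-2d&\text{if $x$ is spoiled,}\\
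d+1&\text{otherwise.}
\end{cases}\]
This is a non-decreasing function of the heights in $B(x,2)$. It equals $2d$ when all these heights are at least $2d$, which has positive probability.

We check that $\zeta\le\eta'$, where
\[\eta'(x):=\eta(x)-\Delta\mathbf 1_A(x)=\eta(x)+2d\,\mathbf 1_A(x)-\#\{y\in A:y\sim x\}.\]
This is clear in the first two cases. Suppose that $x$ is not spoiled. If $x\in A$, then $\eta'(x)\ge2d-d/2-t>d$. If $x\notin A$, then $\eta(x)>d+2t$ and $x$ has fewer than $2t$ neighbours in $A$, so again $\eta'(x)>d$. Consequently, if $u$ is a stabilizer of $\eta$, then $u+\mathbf 1_A$ is a stabilizer of $\zeta$.

It remains to bound the probability that $0$ is spoiled. There are $2d^2$ sites at graph distance two from $0$, and each is adjacent to at most two neighbours of $0$. If $0$ has $t$ crowded neighbours, at least $t(t-1)/2$ of these sites are low. Hence
\[\PP(\zeta(0)\le d)\le 4^d d^{-15d}+(2d^2\cdot d^{-30})^{t(t-1)/2},\]
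which is at most $(100d)^{-10d}$ for large $d$.
\end{proof}

From now on $d\ge2$ is fixed, and so is an admissible $\zeta$. A function of $R$ is \emph{negligible} if it is $O(R^{-a})$ for every $a>0$. The implied constants may depend on $d$ and on the law of $\zeta$.

\section{Hierarchy of defects}
\label{sec:defects}

Set $\rho_0=100d$ and $\rho_{k+1}=\rho_k^8$.

\begin{definition}[Defects and retained sites]
The set of \emph{defects} of level $0$ is $D_0=\{x:\zeta(x)\le d\}$. A site $x$ belongs to $D_{k+1}$ if $B(x,\rho_{k+1}/2)$ contains $\rho_k$ points of $D_k$ at pairwise distances greater than $2\rho_k$.

The sets of \emph{retained sites} are $W_0=\ZZ^d$,
\[W_{k+1}=\{x\in W_k: x\in D_{k+1}\text{ or }\dist(x,D_k)>\rho_k^6\},\qquad W=\bigcap_kW_k.\]
\end{definition}

Thus we discard the surroundings of $D_k$ only where $D_k$ is sparse. This keeps the discarded components small.

\begin{lemma}[Clean shell]\label{lem:shell}
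Let $x\notin D_{k+1}$ and write $\rho=\rho_k$.
\begin{enumerate}
\item There is a set $C\subset D_k$ of fewer than $\rho$ points such that the balls $B(c,2\rho)$, $c\in C$, cover $D_k\cap B(x,\rho^8/2)$.
\item For some integer $r\in[0,3\rho^7]$, the shell $S=B(x,r+\rho)\setminus B(x,r)$ is at distance greater than $\rho^6$ from $D_k$. In particular $S\cap W_{k+1}=S\cap W_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take for $C$ a maximal subset of $D_k\cap B(x,\rho^8/2)$ with pairwise distances greater than $2\rho$. The shell can come within $\rho^6$ of $B(c,2\rho)$ only if $r$ differs from $|c-x|$ by at most $\rho^6+3\rho$. Each $c\in C$ thus excludes at most $3\rho^6$ values of $r$, and some value remains. Points outside $B(x,\rho^8/2)$ are farther than $\rho^6$ from all these shells.
\end{proof}

\begin{lemma}[Small components]\label{lem:components}
Every component of $\ZZ^d\setminus W_k$ has diameter at most $\rho_k/2$.
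\end{lemma}

\begin{proof}
This is vacuous for $k=0$. Assume it for $k$, and write $\rho=\rho_k$. A component of $\ZZ^d\setminus W_{k+1}$ is either a component of $\ZZ^d\setminus W_k$ or contains some $x\in W_k\setminus W_{k+1}$. In the second case $x\notin D_{k+1}$, so there is a clean shell $S$ around $x$. A path crossing $S$ and avoiding $W_{k+1}$ would contain a path of diameter at least $\rho-1$ avoiding $W_k$, which is impossible. The component therefore lies in $B(x,4\rho^7)$, and $8\rho^7\le\rho^8/2$.
\end{proof}

\begin{definition}[Level and radius]
Let $\kappa(x)$ be the least $k$ such that $\dist(x,D_l)>\rho_l^7$ for all $l\ge k$, or $\infty$ if there is none. With $\rho_\infty=\infty$, the \emph{radius} of $x$ is
\[m(x)=\begin{cases}0&\text{if $\kappa(x)=0$ and $\zeta(x)\ge2d$,}\\ \rho_{\kappa(x)}&\text{otherwise.}\end{cases}\]
\end{definition}

If $\kappa(x)=k<\infty$, then every point of $B(x,\rho_k)$ is farther than $\rho_l^6$ from $D_l$ for all $l\ge k$. Together with Lemma~\ref{lem:components}, this gives
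\begin{equation}\label{eq:level}
x\notin D_k\qquad\text{and}\qquad W\cap B(x,\rho_k)=W_k\cap B(x,\rho_k)\ne\emptyset.
\end{equation}

\begin{lemma}[Law of the radii]\label{lem:radii}
The field $m$ is a non-increasing function of $\omega$ that commutes with translations. Moreover:
\begin{enumerate}
\item $\PP(m(0)=0)>0$;
\item $\PP(m(0)>R)$ is negligible;
\item for $R\ge2$ there is a function $m_R(0)$ of $\omega|_{B(0,R)}$ such that $\PP(m(0)\ne m_R(0))$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Increasing $\omega$ increases $\zeta$ and shrinks every $D_k$, which gives monotonicity. By induction, the event $\{x\in D_k\}$ depends only on $\omega|_{B(x,\rho_k)}$. Its probability $q_k$ therefore satisfies
\[q_{k+1}\le\bigl(\rho_k^{9d}q_k\bigr)^{\rho_k}.\]
Since $q_0\le\rho_0^{-10d}$ and $\rho_k\ge80$, another induction gives
\[q_k\le\rho_k^{-10d},\qquad q_{k+1}\le\rho_k^{-d\rho_k}\le\exp\bigl(-\rho_{k+1}^{1/8}\bigr).\]
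It follows that
\[\PP(\kappa(0)>k)\le\sum_{l\ge k}(3\rho_l^7)^dq_l\]
is less than $1/2$ for $k=0$, and decays faster than every power of $\rho_k$.

Item 1 follows from Harris's inequality. For item 2, take the largest $k$ with $\rho_k\le R$. Then $\rho_k>R^{1/8}$, and $m(0)>R$ implies $\kappa(0)>k$. For item 3, take the least $k$ with $2\rho_k^7>R$, and define $m_R(0)$ as $m(0)$ but with the sets $D_l$, $l\ge k$, replaced by the empty set. The two values agree unless $\kappa(0)>k$.
\end{proof}

We define $m_R(x)$ for other sites $x$ by translation.

\section{Critical density for sandpiles on \texorpdfstring{$\ZZ^d$}{Zd}}
\label{sec:main}

Suppose that $\zeta$ has a stabilizer $u$. In Subsection~\ref{sec:geometry} we show that the set where $u|_W$ is minimal has no locally extreme point. Borrowing a word from \cite{ELT24}, we call such a set a fortress. We also show that a large ball can touch a fortress only along a piece of smaller dimension.

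In Subsection~\ref{sec:probargs} we prove, by induction on the dimension, that large pieces of fortress have negligible probability. Hence no stabilizer exists.

\subsection{Geometric and combinatorial ingredients}
\label{sec:geometry}

The source of the constant $d$ is a rounding effect. If a linear function with no integer slope touches an integer-valued function $u$ from below, then every second difference of $u$ at the contact point is at least $1$, so $\Delta u\ge d$ there. Outside $D_0$ a stabilizer satisfies $\Delta u\le d-2$. We can therefore afford one coordinate with an integer slope, and we shall use it to bend test functions around defects.

\begin{definition}[Ramp]
A function $f:\ZZ\to\RR$ is \emph{strict} if, for some $n\in\ZZ$, all its increments $f(t+1)-f(t)$ lie in $(n,n+1)$. It is \emph{semi-strict} if, for some $n\in\ZZ$, they all lie in $[n,n+1)$ or all lie in $(n,n+1]$.

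A \emph{ramp} is a function $\Phi(y)=\sum_{j=1}^df_j(y_j)$ in which every $f_j$ is semi-strict and at least $d-1$ of them are strict. It is a \emph{strict ramp} if all $f_j$ are strict.
\end{definition}

We say that $\Psi$ \emph{supports} $\Phi$ at $z$ on a set $B\ni z$ if $\Psi\le\Phi$ on $B$ and $\Psi(z)=\Phi(z)$. A \emph{box} is a product of finite integer intervals.

\begin{lemma}[Bending a ramp]\label{lem:bending}
Let $\rho=\rho_k$ and let $\Phi$ be a strict ramp. Let $Q$ be a box and $C$ a non-empty set of at most $\rho$ points, with $B(c,2\rho^4)\subset Q$ for all $c\in C$. There is a function $\Phi_Q:\ZZ^d\to\RR$, equal to $\Phi$ outside $Q$, such that:
\begin{enumerate}
\item for every $z$, some ramp supports $\Phi_Q$ at $z$ on $B(z,\rho)$;
\item if $\dist(z,C)\le2\rho$, some function $\Psi$ with $\Delta\Psi>4d$ on $B(z,\rho)$ supports $\Phi_Q$ at $z$ on $\ZZ^d$.
\end{enumerate}
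\end{lemma}

\begin{proof}
We construct one function for each face of $Q$. Fix a coordinate $j$, let $b$ be its largest value on $Q$, and let the increments of $f_j$ lie in $(n,n+1)$. Put
\[J=\{t\in\ZZ:|t-c_j|\le3\rho\text{ for some }c\in C\},\qquad N=5d\,\#J\le35d\rho^2.\]
Define $g(t)=f_j(t)$ for $t\ge b$, and for $t<b$ set
\[g(t+1)-g(t)=n+1+\min\left\{5d\,\#\bigl(J\cap(-\infty,t]\bigr),\ \frac12\left\lfloor\frac{b-1-t}{2\rho}\right\rfloor\right\}.\]
These increments exceed those of $f_j$, so $g\le f_j$.

Let $t_*=b-\frac32\rho^4$. Since $\rho\ge100d$, we have $4\rho N\le\frac75\rho^4$. For $t<t_*+\rho$ the second term of the minimum is thus at least $N$, and the minimum equals the first term. Also $\max J\le b-2\rho^4+3\rho\le t_*-\rho$, so for $t\ge t_*-\rho$ the first term equals $N$. We deduce three properties.
\begin{enumerate}
\item[(a)] If $s\le t_*$, then $g$ is convex on $[s-\rho,s+\rho]$. It is supported there at $s$ by an affine function, which is semi-strict.
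\item[(b)] If $s>t_*$, the $2\rho$ increments of $g$ on $[s-\rho,s+\rho]$ either all lie in $(n,n+1]$ or all belong to a pair of consecutive elements of $\frac12\ZZ$. So $g$ agrees there with a semi-strict function.
\item[(c)] If $t\in J$, then $g(t+1)-2g(t)+g(t-1)=5d$.
\end{enumerate}

Replacing $f_j$ by $g$ in $\Phi$ gives a function that is at most $\Phi$, with equality when $y_j\ge b$. Call it a \emph{branch}. Reflecting the $j$-th coordinate gives a branch for the opposite face. Let $\Phi_Q$ be the maximum of the $2d$ branches. It equals $\Phi$ outside $Q$.

Given $z$, choose a branch $\Psi$ that attains the maximum at $z$. It supports $\Phi_Q$ at $z$ on $\ZZ^d$, and $d-1$ of its summands are strict. Item 1 follows from (a) and (b). If $\dist(z,C)\le2\rho$, then (c) applies throughout $B(z,\rho)$. Strict functions have second differences greater than $-1$, so $\Delta\Psi>5d-(d-1)>4d$ on this ball.
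\end{proof}

The next proposition is the main step. Bending uses up the one coordinate that is allowed not to be strict. We recover it at each scale by first making a strict descent, which leaves room to perturb the ramp.

\begin{proposition}[Minimum principle on retained sites]\label{prop:descent}
Let $u$ be a stabilizer of $\zeta$. For every $k$, every $x\in W_k\setminus D_k$ and every ramp $\Phi$, there is $y\in W_k\cap B(x,\rho_k)$ such that
\[(u-\Phi)(y)<(u-\Phi)(x).\]
\end{proposition}

\begin{proof}
We have $\Delta u<4d$ everywhere, and $\Delta u\le d-2$ outside $D_0$.

Let $k=0$, and suppose that no neighbour of $x$ has the required property. As $u$ takes integer values,
\[u(x+e_j)-2u(x)+u(x-e_j)\ge\bigl\lceil f_j(x_j+1)-f_j(x_j)\bigr\rceil-\bigl\lfloor f_j(x_j)-f_j(x_j-1)\bigr\rfloor.\]
The right side is $1$ if $f_j$ is strict, and is non-negative if $f_j$ is semi-strict. Thus $\Delta u(x)\ge d-1$, a contradiction.

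Assume the statement for $k$, write $\rho=\rho_k$, and let $x\in W_{k+1}\setminus D_{k+1}$. By the definition of $W_{k+1}$, we have $x\in W_k$ and $\dist(x,D_k)>\rho^6$. The induction hypothesis gives $x'\in W_k\cap B(x,\rho)$ with
\[\gamma:=(u-\Phi)(x)-(u-\Phi)(x')>0.\]
Choose a strict ramp $\Phi'$ with $|\Phi'-\Phi|<\gamma/2$ on $B(x,\rho^8)$. This is possible: if $f_j$ has increments in $[n,n+1]$, replace it by $(1-\delta)f_j(t)+\delta(n+\frac12)t$ with $\delta>0$ small.

Take $C$, $r$ and $S$ from Lemma~\ref{lem:shell}. Start with the boxes $B(c,2\rho^4)$, $c\in C$. As long as two boxes are within distance $2\rho$, replace them by the smallest box containing both. Each final box meets $D_k$ and has diameter at most $\rho(4\rho^4+2\rho)\le5\rho^5$. In particular, no final box meets $S\cup\{x'\}$.

Apply Lemma~\ref{lem:bending} to $\Phi'$ and to each final box $Q$, with the points of $C$ from which $Q$ was formed. Let $\widetilde\Phi$ equal $\Phi'_Q$ on each $Q$, and $\Phi'$ elsewhere. A ball of radius $\rho$ meets at most one final box. On such a ball, $\widetilde\Phi$ agrees with $\Phi'_Q$ if the ball meets $Q$, and with $\Phi'$ if it meets no box.

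\begin{claim}
For every $z\in W_k\cap B(x,r)$ there is $z'\in W_k\cap B(z,\rho)$ with $(u-\widetilde\Phi)(z')<(u-\widetilde\Phi)(z)$.
\end{claim}

\begin{proof}[Proof of the claim]
It suffices to prove the inequality with $\widetilde\Phi$ replaced by a function $\Psi$ that supports it at $z$ on $B(z,\rho)$.

If $z\notin D_k$, we can take $\Psi$ to be a ramp and apply the induction hypothesis.

If $z\in D_k$, then $\dist(z,C)\le2\rho$, and we can take $\Psi$ with $\Delta(u-\Psi)<0$ on $B(z,\rho)$. Every site of this ball has a neighbour where $u-\Psi$ is strictly smaller. Follow such steps from $z$ until the first return to $W_k$. Before that return, the path stays in one component of $\ZZ^d\setminus W_k$ and repeats no site. By Lemma~\ref{lem:components} the return occurs, and the whole path stays within distance $\rho/2+2\le\rho$ of $z$. Its endpoint is the required $z'$.
\end{proof}

Let $y$ minimize $u-\widetilde\Phi$ on the finite set $W_k\cap B(x,r+\rho)$, which contains $x'$. By the claim, $y\in S$. Hence $y\in W_{k+1}\cap B(x,\rho^8)$. Since $\widetilde\Phi=\Phi'$ at both $y$ and $x'$, we have $(u-\Phi')(y)\le(u-\Phi')(x')$. Therefore
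\[(u-\Phi)(y)<(u-\Phi)(x')+\gamma=(u-\Phi)(x).\qedhere\]
\end{proof}

\begin{definition}[Fortress]
A non-empty set $Z\subset\ZZ^d$ is a \emph{fortress} if every $y\in Z$ satisfies
\begin{equation}\label{eq:fortress}
y\in\conv\bigl((Z\cap B(y,m(y)))\setminus\{y\}\bigr).
\end{equation}
Given a ball $B$, a non-empty set $Z\subset B$ is a \emph{fortress in $B$} if \eqref{eq:fortress} holds for all $y\in Z$ with $B(y,m(y))\subset B$. Its \emph{dimension} is that of its affine span.
\end{definition}

We record three consequences of the definition.
\begin{enumerate}
\item[(F1)] A fortress in $B$ contains no site of radius $0$.
\item[(F2)] If $Z$ is a fortress, or a fortress in a ball containing the ball $B'$, then $Z\cap B'$ is empty or a fortress in $B'$.
\item[(F3)] If $Z$ is a fortress in $B$ and $P$ is a non-empty face of $\conv Z$, then $Z\cap P$ is a fortress in $B$. Indeed, a convex combination of points of $Z$ that lies in $P$ gives positive weight only to points of $P$.
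\end{enumerate}
Here and below, a polytope counts as one of its own faces.

\begin{corollary}[Stabilizers give fortresses]\label{cor:fortress}
If $\kappa$ is finite everywhere and $\zeta$ has a stabilizer $u$, then a fortress exists.
\end{corollary}

\begin{proof}
By \eqref{eq:level}, $W$ is non-empty. Since $u$ takes values in $\NN$, so is
\[Z=\{x\in W:u(x)=\min\nolimits_Wu\}.\]
Let $x\in Z$ and $k=\kappa(x)$. If $m(x)=0$, then all neighbours of $x$ lie in $W$ by \eqref{eq:level}. This gives $\Delta u(x)\ge0$, which is incompatible with $\zeta(x)\ge2d$. So $m(x)=\rho_k$.

Suppose that \eqref{eq:fortress} fails at $x$. Then there is a vector $\theta$ with $\theta\cdot(y-x)<0$ for all $y\in Z\cap B(x,\rho_k)$ other than $x$. After perturbing and rescaling it, we may assume that $0<|\theta_j|<1/(d\rho_k)$ for all $j$. Then $y\mapsto\theta\cdot y$ is a ramp. Proposition~\ref{prop:descent} and \eqref{eq:level} give $y\in W\cap B(x,\rho_k)$ with
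\[0\le u(y)-u(x)<\theta\cdot(y-x)<1.\]
Thus $y\in Z$ and $\theta\cdot(y-x)>0$, a contradiction.
\end{proof}

The last geometric ingredient lowers the dimension.

\begin{lemma}[Touching by a large ball]\label{lem:touching}
Let $Z\subset\ZZ^d$ be finite, with affine span $V$ of dimension $j\ge1$. Let $a\in V$, and let $z\in Z$ minimize $\|z-a\|$. If $\ell\ge1$ and $\|z-a\|>(2d\ell)^{d+1}$, then $z$ lies in a face of $\conv(Z\cap B(z,\ell))$ of dimension less than $j$.
\end{lemma}

\begin{proof}
Translate so that $z=0$, and let $K=\conv(Z\cap B(0,\ell))$. If the conclusion fails, then $K$ spans $V$ and has $0$ in its relative interior.

Every $y\in Z\cap B(0,\ell)$ satisfies $\|y-a\|\ge\|a\|$, and hence
\[\frac{y\cdot a}{\|a\|}\le\frac{\|y\|^2}{2\|a\|}\le\frac{d\ell^2}{2\|a\|}.\]
The ray from $0$ towards $a$ therefore leaves $K$ through a facet whose affine span is at Euclidean distance $h$ from $0$, with $0<h\le d\ell^2/(2\|a\|)$.

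Choose $j$ affinely independent vertices of this facet. They are linearly independent integer vectors, so their Gram determinant is at least $1$. The parallelepiped they generate thus has $j$-dimensional volume at least $1$. Subtracting one of the vectors from the others shows that this volume is at most $h(2\sqrt d\,\ell)^{j-1}$. Hence
\[\|a\|\le\tfrac12d\ell^2(2\sqrt d\,\ell)^{j-1}\le(2d\ell)^{d+1},\]
a contradiction.
\end{proof}

\subsection{Probabilistic estimates}
\label{sec:proba}\label{sec:probargs}

For $0\le j\le d$ and integers $R\ge1$, let $F_j(x,R)$ be the event that $x$ belongs to a fortress in $B(x,R)$ of dimension at most $j$. This event is determined by the radii in $B(x,R)$, and it is preserved when radii increase. It is therefore decreasing in $\omega$. Put $p_j(R)=\PP(F_j(0,R))$.

A single point $\{0\}$ is a fortress in $B(0,R)$ only if $m(0)>R$. So $p_0$ is negligible by Lemma~\ref{lem:radii}. For the next four lemmas, we fix $1\le j\le d$ and \emph{assume that $p_{j-1}$ is negligible}. Lemmas~\ref{lem:bound}, \ref{lem:approx} and~\ref{lem:dots} adapt the uniform bound, the uniform approximation and the polka dot argument of \cite{ELT24}.

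Let $\ell(n)=\lfloor n^{1/(d+2)}\rfloor$. Choose an integer $n_0\ge1$ so large that
\begin{equation}\label{eq:n0}
n-\tfrac12>(2d\,\ell(n))^{d+1}\quad\text{for all }n>n_0,
\qquad
\sum_{n>n_0}(3n)^dp_{j-1}(\ell(n))\le\tfrac12.
\end{equation}

\begin{definition}[Nucleus]
A site $c$ is a \emph{nucleus} if $m=0$ on $B(c,n_0)$ and, for every $z$ with $|z-c|>n_0$, the event $F_{j-1}(z,\ell(|z-c|))$ fails. We write $G_c$ for the event that $c$ is a nucleus.
\end{definition}

\begin{lemma}[Fortresses avoid nuclei]\label{lem:avoid}
Let $R\ge4$. Let $Z\ni0$ be a fortress in $B(0,R)$ whose affine span $V$ has dimension $j$. If $a\in V$ and $\|a\|\le R/8$, then no site $c$ with $|c-a|\le1/2$ is a nucleus.
\end{lemma}

\begin{proof}
Suppose that such a site $c$ is a nucleus. Let $z\in Z$ minimize $\|z-a\|$, and put $n=|z-c|$. By (F1), $n>n_0$. Since $0\in Z$, we have $\|z-a\|\le R/8$. Thus $|z|\le R/4$ and $n\le R/4$, so that $B(z,\ell(n))\subset B(0,R)$.

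We also have $\|z-a\|\ge n-\frac12$. By \eqref{eq:n0} and Lemma~\ref{lem:touching}, $z$ lies in a face of $\conv(Z\cap B(z,\ell(n)))$ of dimension less than $j$. By (F2) and (F3), the event $F_{j-1}(z,\ell(n))$ occurs, a contradiction.
\end{proof}

\begin{lemma}[Density of nuclei]\label{lem:bound}
The probability $\alpha=\PP(G_c)$, which does not depend on $c$, is positive.
\end{lemma}

\begin{proof}
Both conditions defining a nucleus are increasing in $\omega$. The second has probability at least $1/2$ by \eqref{eq:n0}. Harris's inequality and Lemma~\ref{lem:radii} give
\[\alpha\ge\tfrac12\,\PP(m(0)=0)^{(2n_0+1)^d}>0.\qedhere\]
\end{proof}

\begin{lemma}[Local approximation]\label{lem:approx}
There is a negligible function $\varepsilon$ with the following property. For every site $c$ and integer $L>n_0$, some event $G_{c,L}$ determined by $\omega|_{B(c,3L)}$ satisfies $\PP(G_c\mathbin{\triangle}G_{c,L})\le\varepsilon(L)$.
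\end{lemma}

\begin{proof}
In the definition of a nucleus, keep only the sites $z$ with $|z-c|\le L$. The resulting event depends on the radii in $B(c,2L)$. Let $G_{c,L}$ be the same event with $m$ replaced by $m_L$. The probability that it differs from $G_c$ is at most
\[\varepsilon(L):=\sum_{n>L}(3n)^dp_{j-1}(\ell(n))+(5L)^d\,\PP(m(0)\ne m_L(0)).\]
Both terms are negligible.
\end{proof}

\begin{lemma}[Polka dots on a line]\label{lem:dots}
The function $p_j$ is negligible.
\end{lemma}

\begin{proof}
Let $R$ be large, $L=\lfloor R^{1/3}\rfloor$ and $M=\lfloor\sqrt R/8\rfloor$. For each non-zero $w\in B(0,R)$ and $1\le i\le M$, fix a site $c_i(w)$ within distance $1/2$ of the point $i\sqrt R\,w/\|w\|$.

Suppose that $F_j(0,R)$ occurs and $F_{j-1}(0,R)$ does not. Then $0$ lies in a fortress in $B(0,R)$ of dimension exactly $j$, and this fortress contains some $w\ne0$. By Lemma~\ref{lem:avoid}, none of $c_1(w),\dots,c_M(w)$ is a nucleus.

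For fixed $w$, these sites are at pairwise distances at least $\sqrt{R/d}-1>6L$. The events $G_{c_i(w),L}$ are therefore independent. Lemmas~\ref{lem:bound} and~\ref{lem:approx}, with a union bound over $w$, give
\[p_j(R)\le p_{j-1}(R)+(3R)^d\Bigl[\bigl(1-\alpha+\varepsilon(L)\bigr)^M+M\varepsilon(L)\Bigr].\]
The right side is negligible.
\end{proof}

This completes the induction on $j$, so $p_d$ is negligible. We can now prove the main results.

\begin{theorem}[Explosion criterion]\label{thm:criterion}
Let $d\ge2$. An admissible configuration on $\ZZ^d$ almost surely has no stabilizer. In particular, let $\eta$ be i.i.d.\ with values in $\NN$, and assume
\[\PP(\eta(0)\le d)\le(100d)^{-10d},\qquad\PP(\eta(0)\ge2d)>0.\]
Then almost surely every site topples infinitely often.
\end{theorem}

\begin{proof}
If $x$ belongs to a fortress, then $F_d(x,R)$ occurs for every $R$, by (F2). Since $p_d(R)\to0$ and there are countably many sites, almost surely no fortress exists. By Lemma~\ref{lem:radii}, $\kappa$ is almost surely finite everywhere. Corollary~\ref{cor:fortress} then shows that there is almost surely no stabilizer. An i.i.d.\ configuration as in the statement is admissible.
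\end{proof}

\begin{theorem}[Critical density of the Poisson sandpile]\label{thm:poisson}
For all sufficiently large $d$,
\[d\le\lambda_c(d)\le d+10\sqrt{d\log d}.\]
In particular, $\lambda_c(d)/d\to1$ as $d\to\infty$.
\end{theorem}

\begin{proof}
The lower bound was recalled in Section~\ref{sec:model}. Let $\lambda=d+10\sqrt{d\log d}$ and $t=\lceil\sqrt{d\log d}\,\rceil$. For Poisson heights of mean $\lambda$, the Chernoff bound gives
\[\PP(\eta(0)\le d+2t)\le\exp\left(-\frac{(\lambda-d-2t)^2}{2\lambda}\right)=d^{-32+o(1)}.\]
This probability only decreases when the mean increases. For large $d$, Lemma~\ref{lem:reduction} therefore applies at every mean at least $\lambda$. By Theorem~\ref{thm:criterion}, the configuration then almost surely has no stabilizer, so it explodes.
\end{proof}

\section{Open questions}
\label{sec:open}

The error term in Theorem~\ref{thm:poisson} comes from Lemma~\ref{lem:reduction}, which needs heights below $d$ to be rare. We do not know whether explosion requires this.

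\begin{question}[Second-order term]
What is the order of $\lambda_c(d)-d$? Is it smaller than the standard deviation $\sqrt d$ of a single height?
\end{question}

Theorem~\ref{thm:criterion} asks for most sites to hold at least $d+1$ grains. One cannot replace $d+1$ by $d-1$, since configurations of mean less than $d$ stabilize. In the remaining case there is no spare grain with which to bend a ramp, and the planar results of \cite{GM97} suggest a different behaviour.

\begin{question}[Background height $d$]
Give each site height $0$, $2d$ or $d$ independently, with probabilities $q$, $p$ and $1-p-q$. For fixed $q>0$, does the configuration stabilize almost surely when $p$ is small enough?
\end{question}

Finally, our nuclei are extremely rare, and we have made no attempt to estimate the volume in which they first appear.

\begin{question}[Finite tori]
Fix $1<a<2$. How large must $n$ be, as a function of $d$, for the Poisson sandpile of mean $ad$ on $(\ZZ/n\ZZ)^d$ to topple forever with probability at least $1/2$?
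\end{question}

\begin{thebibliography}{BTW87}

\bibitem[BTW87]{BTW87} P. Bak, C. Tang and K. Wiesenfeld. Self-organized criticality: an explanation of the $1/f$ noise. \emph{Phys. Rev. Lett.} 59 (1987).

\bibitem[BT15]{BT15} T. Bodineau and A. Teixeira. Interface motion in random media. \emph{Comm. Math. Phys.} 334 (2015).

\bibitem[Bou24]{BR24} A. Bou-Rabee. A shape theorem for exploding sandpiles. \emph{Ann. Appl. Probab.} 34 (2024).

\bibitem[Dha90]{Dha90} D. Dhar. Self-organized critical state of sandpile automaton models. \emph{Phys. Rev. Lett.} 64 (1990).

\bibitem[Ent87]{vE87} A. C. D. van Enter. Proof of Straley's argument for bootstrap percolation. \emph{J. Stat. Phys.} 48 (1987).

\bibitem[ELT24]{ELT24} S. Esnay, V. Lutfalla and G. Theyssier. Bootstrap percolation on rhombus tilings. arXiv:2409.02520 (2024).

\bibitem[FLP10]{FLP10} A. Fey, L. Levine and Y. Peres. Growth rates and explosions in sandpiles. \emph{J. Stat. Phys.} 138 (2010).

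\bibitem[FLW10]{FLW10} A. Fey, L. Levine and D. B. Wilson. Approach to criticality in sandpiles. \emph{Phys. Rev. E} 82 (2010).

\bibitem[FMR09]{FMR09} A. Fey, R. Meester and F. Redig. Stabilizability and percolation in the infinite volume sandpile model. \emph{Ann. Probab.} 37 (2009).

\bibitem[FR05]{FR05} A. Fey-den Boer and F. Redig. Organized versus self-organized criticality in the abelian sandpile model. \emph{Markov Process. Related Fields} 11 (2005).

\bibitem[G\'ac01]{Gac01} P. G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).

\bibitem[GH19]{GH19} J. Gravner and A. E. Holroyd. Polluted bootstrap percolation with threshold two in all dimensions. \emph{Probab. Theory Related Fields} 175 (2019).

\bibitem[GM97]{GM97} J. Gravner and E. McDonald. Bootstrap percolation in a polluted environment. \emph{J. Stat. Phys.} 87 (1997).

\bibitem[Har60]{Har60} T. E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56 (1960).

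\bibitem[HJL19]{HJL19} R. D. Hough, D. C. Jerison and L. Levine. Sandpiles on the square lattice. \emph{Comm. Math. Phys.} 367 (2019).

\bibitem[Mor17]{Mor17} R. Morris. Bootstrap percolation, and other automata. \emph{European J. Combin.} 66 (2017).

\bibitem[PS13]{PS13} W. Pegden and C. K. Smart. Convergence of the Abelian sandpile. \emph{Duke Math. J.} 162 (2013).

\bibitem[Sch92]{Sch92} R. H. Schonmann. On the behavior of some cellular automata related to bootstrap percolation. \emph{Ann. Probab.} 20 (1992).

\end{thebibliography}

\end{document}
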